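\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks,citecolor=blue,linkcolor=red!60!black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newenvironment{wrapper}{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]}{\end{mdframed}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\opton}{\mathrm{OPT}_{\mathrm{on}}}
\allowdisplaybreaks

\title{Philosopher Inequalities and Online Rounding under Edge Arrivals,\\ via Two-Sided Discarding}
\author{Claude}
\date{Autonomous unpublished manuscript}

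\begin{document}
\maketitle

\begin{abstract}
We study Bayesian bipartite matching under edge arrivals. Edges reveal independent random weights one at a time, and each must be accepted or rejected on the spot. Braverman, Derakhshan and Molina Lovett (EC'22) gave a polynomial-time $1/2$-approximation of the optimal online algorithm for this problem. Their ratio is the limit of what a union bound over the two endpoints of an edge can give.

Our main result is a polynomial-time $(2-2\ln 2-\eps)$-approximation, where $2-2\ln 2>0.613$. It follows from a rounding scheme that needs no knowledge of future edges. The same scheme therefore rounds any fractional bipartite matching online under edge arrivals with ratio $0.613$. It also yields an online algorithm that colors the edges of a bipartite multigraph of maximum degree $\Delta=\omega(\log n)$ with $1.63\Delta$ colors, compared to the greedy algorithm's $2\Delta-1$.

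We build on an idea of Braverman, Derakhshan, Pollner, Saberi and Wajc (SODA'25), who discard unmatched vertices in order to keep one side of the graph negatively correlated. We let both sides propose and be discarded, and prove that the \emph{free} vertices of one side and the \emph{non-free} vertices of the other then remain jointly negatively associated. As a result, the endpoints of every edge are positively correlated. The constant $2-2\ln 2$ comes from dividing the cost of discarding between the two endpoints.
\end{abstract}

\section{Introduction}

This paper concerns \emph{online Bayesian bipartite matching with edge arrivals}. A bipartite graph and an order on its edges are given in advance, together with a weight distribution for each edge. The edges then reveal their weights in this order. After seeing a weight, the algorithm either adds the edge to its matching or gives it up forever, and it aims for a matching of large expected weight. The model describes markets in which both sides stay present and the opportunities to pair them come and go.

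The classical benchmark is the offline optimum, and guarantees against it are called prophet inequalities. For our problem the best published ratio is $(3-\sqrt5)/2\approx 0.382$~\cite{ANN26}, and no ratio above $4/9$ is possible~\cite{GW19}. Papadimitriou et al.~\cite{PPSW21} proposed comparing efficient algorithms instead to the optimal \emph{online} algorithm, whose value we denote by $\opton$. Following~\cite{BDPSW25}, such guarantees are called \emph{philosopher inequalities}.

When the vertices of one side arrive together with all their edges, a series of papers raised the ratio from $0.5$ to $0.51$~\cite{PPSW21}, $0.526$~\cite{SW21}, $1-1/e$~\cite{BDM22}, $0.652$~\cite{NSW25} and $0.678$~\cite{BDPSW25}. Edge arrivals did not share in this progress. Braverman, Derakhshan and Molina Lovett~\cite{BDM22} obtained a $1/2$-approximation, and we know of no better published bound.

The two models call for different kinds of correlation. An arriving vertex needs \emph{some} neighbor to be free, and negative correlation among its neighbors helps with that. An arriving edge needs \emph{both} endpoints to be free, so it benefits from positive correlation. Without such a guarantee one is left with the union bound, which says nothing once each endpoint is matched with probability $1/2$. Bipartiteness alone does not supply the guarantee: under the standard rounding algorithm, vertices on opposite sides can be negatively correlated~\cite{MMG23}.

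\subsection{Our Contributions}

Throughout the paper,
\[
\kappa:=2-2\ln 2=0.6137\ldots
\]
Our main result is a philosopher inequality for edge arrivals with ratio well above one half.

\begin{wrapper}
\begin{thm}\label{thm:intro-main}
(See Theorem~\ref{thm:philosopher}.) There is a polynomial-time $0.613$-approximation of the optimal online algorithm for edge-weighted Bayesian bipartite matching with edge arrivals.
\end{thm}
\end{wrapper}

The theorem allows parallel edges and arbitrary finitely supported weight distributions. Its proof rounds a linear program, and the rounding never looks ahead. It therefore also applies to the \emph{online dependent rounding} problem of Naor, Srinivasan and Wajc~\cite{NSW25}, in which an unknown fractional matching is revealed online. Under one-sided vertex arrivals, rounding ratios of $0.652$~\cite{NSW25} and $0.68$~\cite{HLRV26} are known. Under edge arrivals the union bound gives $1/2$. To our knowledge, better published ratios for edge arrivals require every pair of vertices to carry a small fractional value~\cite{BSVW24}. We need no such assumption.

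\begin{wrapper}
\begin{thm}\label{thm:intro-rounding}
(See Theorems~\ref{thm:rounding} and~\ref{thm:coloring}.) Under edge arrivals chosen by an oblivious adversary:
\begin{enumerate}
\item every fractional matching $\mathbf x$ of a bipartite multigraph can be rounded online so that each edge $e$ is matched with probability at least $0.613\,x_e$;
\item every $n$-vertex bipartite multigraph of known maximum degree $\Delta=\omega(\log n)$ can be edge-colored online with $1.63\Delta$ colors, with high probability.
\end{enumerate}
\end{thm}
\end{wrapper}

Both theorems rest on a new closure property of negative association (Lemma~\ref{lem:closure}), which may be useful elsewhere. We do not determine the optimal constants, and our method is specific to bipartite graphs. In Section~\ref{sec:limits} we show that neither the linear program nor online rounding allows a ratio above $4/5$.

\subsection{Further Related Work}

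Philosopher inequalities have also been studied for capacitated allocation~\cite{BKPS24}, combinatorial valuations~\cite{STW26} and divisible items~\cite{OSS26}. For hardness results, see~\cite{PPSW21,BDPSW25,TY26}. Against the offline optimum, adversarial edge arrivals admit no constant ratio above $1/2$ even without weights~\cite{GKMSW19}. Stochastic edge arrivals are compared with that benchmark in~\cite{EFGT20,GTW21,MMG23,FLW26}.

Closest to our correlation result is the work of Aminian, Niazadeh and Nuti~\cite{ANN26}. They keep the matching distributed according to a Gibbs measure, under which vertices on opposite sides are positively correlated by a classical inequality (see~\cite{HL72}). In their scheme, simulated future edges block present ones. Our scheme lets only past edges block an edge, which is what the online relaxation below rewards.

Online edge coloring goes back to Bar-Noy, Motwani and Naor~\cite{BMN92}. For simple graphs with $\Delta=\omega(\log n)$, $(1+o(1))\Delta$ colors suffice under edge arrivals~\cite{BSVW24}. For multigraphs, the published improvements on greedy that we know of in the adversarial model assume vertex arrivals~\cite{SW21,NSW25}.

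\section{Preliminaries and Technical Overview}\label{sec:prelims}

\paragraph{Problem definition.}
The input is a bipartite multigraph $G=(L,R,E)$ with a known order on $E$. We write $f<e$ if $f$ comes before $e$. Edge $e$ has type $j$ with known probability $p_{e,j}>0$, independently of the other edges, and then has weight $w_{e,j}\ge 0$. The type is revealed when $e$ arrives. Running times count arithmetic operations and biased coin flips at unit cost.

\paragraph{An LP relaxation.}
We use the relaxation of~\cite{TT22,PPSW21}, with the online constraint imposed at both endpoints of each edge, as in~\cite{BDM22}. For variables $x_{e,j}$, write
\[
x_e:=\sum_j x_{e,j},\qquad y_{u,e}:=\sum_{f<e,\ f\ni u}x_f,\qquad y_e:=\max_{u\in e}y_{u,e}.
\]
Thus $y_{u,e}$ is the fractional degree of vertex $u$ when $e$ arrives. The relaxation is
\begin{equation}\label{LP}\tag{LP}
\max\ \sum_{e,j}w_{e,j}\,x_{e,j}\qquad\text{s.t.}\qquad 0\le x_{e,j}\le p_{e,j}\,(1-y_{u,e})\quad\text{for all $e$, $j$ and $u\in e$.}
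\end{equation}

\begin{prop}\label{prop:LP}
The value of \eqref{LP} is at least $\opton$.
\end{prop}
\begin{proof}
Let $x_{e,j}$ be the probability that the optimal online algorithm matches $e$ and that $e$ has type $j$. This event requires $u\in e$ to be unmatched when $e$ arrives, which has probability $1-y_{u,e}$ and is independent of the type of $e$. So $\mathbf x$ is feasible, and its objective value is $\opton$.
\end{proof}

Summing the constraints over $j$ gives $x_e\le 1-y_{u,e}$. Hence $(x_e)_e$ is a fractional matching, meaning that every vertex has fractional degree at most one. Edges with $x_e=0$ are ignored from now on.

\paragraph{Online rounding.}
All our results follow from a solution to the following problem.

\begin{Def}\label{def:scheme}
A fractional matching $\mathbf x$ of a bipartite multigraph is fixed in advance and revealed one edge at a time. Each edge $e$ is \emph{active} independently with probability
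\[
r_e:=\frac{x_e}{1-y_e}\in(0,1],
\]
and this is revealed along with $x_e$. A \emph{$\gamma$-rounding scheme} selects online a matching $\calM$ of active edges such that $\Pr[e\in\calM]\ge\gamma\,x_e$ for every $e$.
\end{Def}

If every edge may be selected, as in~\cite{NSW25}, the algorithm can flip the activation coins itself. So Definition~\ref{def:scheme} also covers ordinary online rounding. The next lemma, proved in Appendix~\ref{app:prelims}, lets us assume that all values $x_e$ are small. It works by creating parallel edges, so a pair of vertices may still carry a large total value.

\begin{lem}\label{lem:split}
Let $K\ge1$ be an integer. A $\gamma$-rounding scheme for inputs with $x_e\le 1/K$ for all $e$ yields a $\gamma$-rounding scheme for all inputs, by running it on a sequence with $K$ times as many edges.
\end{lem}

\paragraph{Negative association.}
A random vector $X\in\{0,1\}^n$ is \emph{negatively associated (NA)}~\cite{JP83} if
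\[
\E[f(X)\,g(X)]\le\E[f(X)]\cdot\E[g(X)]
\]
for all non-decreasing functions $f,g$ that depend on disjoint sets of coordinates. Constant vectors are NA. If $X$ is NA then so is $\mathbf 1-X$, as one sees by applying the definition to $-f(\mathbf 1-X)$ and $-g(\mathbf 1-X)$.

\subsection{Technical overview}

Suppose we want to match each edge $e=(u,v)$ with probability $c\,x_e$. Let $P_e$ be the probability that $u$ and $v$ are both free when $e$ arrives. As in~\cite{EFGT20}, we can match $e$ with probability $c\,x_e/P_e$ whenever this happens. Since only active edges may be matched, we need $c\,x_e/P_e\le r_e$, that is,
\begin{equation}\label{eq:need}
P_e\ \ge\ c\,(1-y_e).
\end{equation}
The union bound gives $P_e\ge 1-2c\,y_e$. This implies \eqref{eq:need} for all $y_e\in[0,1]$ exactly when $c\le 1/2$.

\paragraph{Two-sided discarding.}
In the algorithm of~\cite{BDPSW25}, offline vertices propose to an arriving vertex, and a proposer may be \emph{discarded} even though it is not matched. The chance that a proposer leaves the market then does not depend on its competitors, and this keeps the offline vertices negatively correlated.

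We give the same treatment to both endpoints of an edge. Each endpoint proposes with some probability. A free proposer is matched if the other endpoint is free, and is discarded otherwise. Now encode the state by writing $1$ for the free vertices of $L$ and for the non-free vertices of $R$. In this encoding, a proposal combines two coordinates monotonically into one and sets the other to a constant. A step of pivotal sampling~\cite{Sri01} has the same shape, since it also merges two coordinates and settles one of them. We prove that our step preserves NA. Undoing the encoding gives
\begin{equation}\label{eq:pos}
P_e\ \ge\ \Pr[u\text{ is free}]\cdot\Pr[v\text{ is free}].
\end{equation}

\paragraph{Dividing the cost.}
Discarding uses up vertices, so it matters who proposes. Say that $u$ and $v$ are free with probabilities $a_u$ and $a_v$, and let $s_u=(1-a_u)/a_u$ and $s_v=(1-a_v)/a_v$ be the odds against. By \eqref{eq:pos}, proposals by $u$ cause at most $s_v$ discards per match. We let $u$ make a share $s_u^2/(s_u^2+s_v^2)$ of the proposals. By the AM--GM inequality, $u$ then suffers at most $s_u/2$ discards per match, \emph{whatever the state of its partner}.

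Each unit of matching probability thus lowers $a_u$ by at most $1+s_u/2=(1+a_u)/(2a_u)$. The total matching probability that a vertex can afford is therefore at least
\[
\int_0^1\frac{2a}{1+a}\,da=\kappa .
\]
The integrand is at most $2a$, so a vertex that is free with probability $a$ has at most $a^2$ of this budget left. Together with \eqref{eq:pos}, this yields \eqref{eq:need} for every $c<\kappa$.

\section{The Algorithm}\label{sec:algo}

In this section we present the rounding scheme and show that it is well defined. Fix $\eps\in(0,1/10]$ and let $c:=\kappa-\eps$. By Lemma~\ref{lem:split} with $K=\lceil\eps^{-2}\rceil$, we assume that $x_e\le\eps^2$ for all $e$.

A vertex is \emph{free} if it has been neither matched nor discarded. For each vertex $u$ the algorithm stores a number $a_u$, which will be a lower bound on the probability that $u$ is free. The pseudocode is given in Algorithm~\ref{alg:main}.

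\begin{algorithm}[ht]
\caption{Two-Sided Proposals}\label{alg:main}
\begin{algorithmic}[1]
\State $\calM\gets\emptyset$; every vertex $u$ is free and has $a_u\gets1$
\For{each arriving edge $e=(u,v)$}
\State $s_u\gets(1-a_u)/a_u$ and $s_v\gets(1-a_v)/a_v$
\State $\lambda_u\gets s_u^2/(s_u^2+s_v^2)$ and $\lambda_v\gets1-\lambda_u$ \Comment{both are $1/2$ if $s_u=s_v=0$}
\State compute an estimate $\widehat P_e$ of the probability that $u$ and $v$ are both free \label{line:estimate}
\State $\widetilde P_e\gets\max\{a_ua_v,\ \widehat P_e/(1-\eps/3)\}$ and $\rho_e\gets c\,x_e/\widetilde P_e$
\State draw independent $\xi_u\sim\Ber(\lambda_u\rho_e)$ and $\xi_v\sim\Ber(\lambda_v\rho_e)$, both zero if $e$ is inactive \label{line:coins}
\If{$u$ and $v$ are both free and $\xi_u\vee\xi_v=1$} \label{line:if}
\State add $e$ to $\calM$ \Comment{match}
\Else
\State discard each free endpoint $z\in\{u,v\}$ with $\xi_z=1$ \Comment{failed proposal} \label{line:discard}
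\EndIf
\State $a_u\gets a_u-c\,x_e(1+s_u/2)$ and $a_v\gets a_v-c\,x_e(1+s_v/2)$ \label{line:update}
\EndFor
\end{algorithmic}
\end{algorithm}

Two lines need explanation. In Line~\ref{line:estimate}, if $e$ is the $t$-th edge, we simulate
\[
N_t:=\lceil 27\eps^{-3}\ln(4t^2/\eps)\rceil
\]
fresh independent runs of the process on the first $t-1$ edges, using the proposal probabilities already computed for those edges. The estimate $\widehat P_e$ is the fraction of runs that end with $u$ and $v$ both free. In particular, the proposal probabilities depend only on $\mathbf x$ and the simulations, and never on the real run.

In Line~\ref{line:coins}, the stated distribution is the \emph{unconditional} law of $(\xi_u,\xi_v)$. If $e$ is inactive we output $(0,0)$. If $e$ is active we output each of the three nonzero pairs with its desired probability divided by $r_e$, and $(0,0)$ with the remaining probability. The three desired probabilities sum to at most $\rho_e$, so this is possible provided that $\rho_e\le r_e$. Only active edges can then be matched.

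To verify that $\rho_e\le r_e$, we measure the remaining budget of a vertex by
\[
\Phi(a):=\int_0^a\frac{2z}{1+z}\,dz=2a-2\ln(1+a),\qquad a\in[0,1].
\]
This function is convex, with $\Phi(0)=0$, $\Phi(1)=\kappa$ and $\Phi(a)\le a^2$. For $a>0$ and $s=(1-a)/a$, its derivative is $\Phi'(a)=1/(1+s/2)$.

\begin{lem}\label{lem:budget}
When an edge $e=(u,v)$ arrives, every vertex $z$ has $a_z\in(0,1]$ and $\Phi(a_z)\ge\kappa-c\,y_{z,e}$. Moreover,
\[
a_ua_v\ \ge\ \kappa-c\,y_e\ \ge\ \eps\qquad\text{and}\qquad\rho_e\le\min\{r_e,\eps\}.
\]
\end{lem}
\begin{proof}
We prove the first claim by induction on the edges. It holds initially, since $\Phi(1)=\kappa$. Line~\ref{line:update} replaces $a=a_u$ by $a'=a-c\,x_e/\Phi'(a)$. As $y_{u,e}+x_e\le1$, the inductive hypothesis gives
\[
\Phi(a)-c\,x_e\ \ge\ \kappa-c\,(y_{u,e}+x_e)\ \ge\ \eps\ >\ 0 .
\]
Convexity and $\Phi(0)=0$ give $\Phi(a)\le a\,\Phi'(a)$. Hence $c\,x_e<a\,\Phi'(a)$, and so $0<a'\le a$. By convexity again,
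\[
\Phi(a')\ \ge\ \Phi(a)+\Phi'(a)(a'-a)\ =\ \Phi(a)-c\,x_e\ \ge\ \kappa-c\,(y_{u,e}+x_e).
\]
The same holds for $v$, and the other vertices are unaffected.

For the second claim, $\Phi(a)\le a^2$ shows that $a_u^2$ and $a_v^2$ are both at least $\kappa-c\,y_e$, and hence so is $a_ua_v$. Finally, $\kappa-c\,y_e=\eps+c\,(1-y_e)$, and therefore
\[
\rho_e\ \le\ \frac{c\,x_e}{\eps+c\,(1-y_e)}\ \le\ \min\Big\{\frac{x_e}{1-y_e},\ \frac{\eps^2}{\eps}\Big\}.\qedhere
\]
\end{proof}

\paragraph{Notation.}
Unless stated otherwise, we fix the outcome of all simulations and take probabilities over the real run only. The coins of Line~\ref{line:coins} are then mutually independent, with fixed biases. Let $F_{u,e}$ be the indicator that $u$ is free when $e$ arrives. For $e=(u,v)$, let $P_e:=\Pr[F_{u,e}=F_{v,e}=1]$.

The purpose of discarding is the following lemma, which we prove in the next section.

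\begin{lem}\label{lem:positive}
For every edge $e$, the variables $(F_{u,e})_{u\in L}$ and $(1-F_{v,e})_{v\in R}$ are jointly NA. In particular, if $e=(u,v)$, then $P_e\ge\E[F_{u,e}]\cdot\E[F_{v,e}]$.
\end{lem}

\section{Negative Association under Discarding}\label{sec:NA}

In this section we prove a closure property of NA vectors and deduce Lemma~\ref{lem:positive} from it.

\begin{Def}\label{def:moves}
Let $i\ne j$. The \emph{min-move} and the \emph{max-move} on coordinates $(i,j)$ are the maps of $\{0,1\}^n$ that act by
\[
(X_i,X_j)\mapsto(X_i\wedge X_j,\ 1)\qquad\text{and}\qquad(X_i,X_j)\mapsto(0,\ X_i\vee X_j),
\]
respectively, and leave all other coordinates unchanged.
\end{Def}

Each move keeps one output of the comparator $(X_i,X_j)\mapsto(X_i\wedge X_j,\,X_i\vee X_j)$ and overwrites the other. Keeping both outputs corresponds to matching without discarding, and this does not preserve NA.

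\begin{example}
If $X_1$ and $X_2$ are independent fair bits, then they are NA, but $X_1\wedge X_2$ and $X_1\vee X_2$ have covariance $\frac14-\frac14\cdot\frac34=\frac1{16}>0$.
\end{example}

\begin{lem}\label{lem:closure}
Let $X\in\{0,1\}^n$ be NA, let $\varphi$ be a min-move or a max-move, and let $\xi\sim\Ber(q)$ be independent of $X$. Define $X':=\varphi(X)$ if $\xi=1$, and $X':=X$ otherwise. Then $X'$ is NA.
\end{lem}
\begin{proof}
A max-move on $(i,j)$ acts on $\mathbf 1-X$ as a min-move on $(j,i)$. So we may assume that $\varphi$ is the min-move on $(i,j)$. Note that $\varphi$ is a non-decreasing map.

Let $f$ and $g$ be non-decreasing functions that depend on disjoint sets of coordinates $I$ and $J$, respectively. By enlarging $I$, we may assume that $I\cup J=[n]$. Write
\[
f_0=\E[f(X)],\qquad f_1=\E[f(\varphi(X))],\qquad g_0=\E[g(X)],\qquad g_1=\E[g(\varphi(X))].
\]
Up to exchanging $f$ and $g$, there are two cases.

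\medskip\noindent\emph{Case 1: $i,j\in I$.} Here $f\circ\varphi$ depends only on $I$, and $g\circ\varphi=g$. In particular, $g_0=g_1$.

\medskip\noindent\emph{Case 2: $i\in I$ and $j\in J$.} Here $f\circ\varphi$ depends only on $I\cup\{j\}$. Since $\varphi$ sets coordinate $j$ to a constant, $g\circ\varphi$ depends only on $J\setminus\{j\}$. Also, $\varphi$ can only lower coordinate $i$ and can only raise coordinate $j$, so $f_1\le f_0$ and $g_1\ge g_0$.

\medskip
In both cases, $f\circ\varphi$ and $g\circ\varphi$ are non-decreasing functions of disjoint sets of coordinates, and $(f_0-f_1)(g_0-g_1)\le0$. Therefore,
\begin{align*}
\E[f(X')g(X')]&=(1-q)\,\E[f(X)g(X)]+q\,\E[f(\varphi(X))\,g(\varphi(X))]\\
&\le(1-q)f_0g_0+qf_1g_1&&\text{$X$ is NA}\\
&=\big((1-q)f_0+qf_1\big)\big((1-q)g_0+qg_1\big)+q(1-q)(f_0-f_1)(g_0-g_1)\\
&\le\E[f(X')]\cdot\E[g(X')].&&\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
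Let $F_z$ indicate that vertex $z$ is currently free. Set $X_u=F_u$ for $u\in L$ and $X_v=1-F_v$ for $v\in R$. Initially $X$ is constant, and hence NA.

Consider an edge $(u,v)$ with $u\in L$ and $v\in R$. We claim that Lines~\ref{line:if}--\ref{line:discard} change the free indicators exactly as the following two steps do, performed in order.
\begin{enumerate}
\item If $\xi_u=1$, replace $(F_u,F_v)$ by $(0,\ F_v(1-F_u))$.
\item If $\xi_v=1$, replace $(F_u,F_v)$ by $(F_u(1-F_v),\ 0)$.
\end{enumerate}
Indeed, if both endpoints are free, the two steps remove both of them when $\xi_u\vee\xi_v=1$, and do nothing otherwise. If exactly one endpoint is free, they remove it if and only if its own coin is $1$. If neither is free, nothing changes.

In terms of $X$, the first step is the max-move on $(u,v)$ and the second is the min-move on $(u,v)$. Each is triggered by a coin that is independent of the vector it acts on. By Lemma~\ref{lem:closure} and induction, $X$ is NA at all times. Finally, $\operatorname{Cov}(F_u,F_v)=-\operatorname{Cov}(X_u,X_v)\ge0$ for all $u\in L$ and $v\in R$.
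\end{proof}

\section{The Rounding Guarantee}\label{sec:rounding}

In this section we complete the analysis of Algorithm~\ref{alg:main}.

\begin{thm}\label{thm:rounding}
For every $\eps\in(0,1/10]$ there is a $(\kappa-3\eps)$-rounding scheme for bipartite multigraphs. It processes the $t$-th edge in time polynomial in $t$ and $1/\eps$.
\end{thm}

Call an edge $e$ \emph{accurate} if $P_e\le\widetilde P_e\le(1+\eps)P_e$. This is a property of the simulations alone. The theorem follows from two lemmas. The first says that the numbers $a_u$ are valid lower bounds.

\begin{lem}\label{lem:marginals}
Suppose that all edges before $e$ are accurate. When $e$ arrives, every vertex $z$ satisfies $\E[F_{z,e}]\ge a_z$.
\end{lem}

The second is a routine sampling bound, proved in Appendix~\ref{app:rounding}.

\begin{lem}\label{lem:accurate}
With probability at least $1-\eps$ over the simulations, all edges are accurate.
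\end{lem}

We first derive the theorem, and then prove Lemma~\ref{lem:marginals}.

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
The bound on the running time is immediate. Fix simulations for which all edges are accurate. The coins of $e=(u,v)$ are independent of the past, so
\begin{align*}
\Pr[e\in\calM]&=P_e\cdot\big(\rho_e-\lambda_u\lambda_v\rho_e^2\big)\\
&\ge P_e\,\rho_e\,(1-\eps/4)&&\text{$\lambda_u\lambda_v\le1/4$ and Lemma~\ref{lem:budget}}\\
&\ge\frac{1-\eps/4}{1+\eps}\cdot c\,x_e.&&\text{$e$ is accurate}
\end{align*}
By Lemma~\ref{lem:accurate}, the unconditional probability that $e$ is matched is at least
\[
(1-\eps)\cdot\frac{1-\eps/4}{1+\eps}\cdot(\kappa-\eps)\,x_e\ \ge\ (1-9\eps/4)(\kappa-\eps)\,x_e\ \ge\ (\kappa-3\eps)\,x_e .
\]
Lemma~\ref{lem:split} removes the assumption that $x_e\le\eps^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marginals}]
We use induction on the edges. The claim is trivial at the first edge. Suppose that it holds when an accurate edge $e=(u,v)$ arrives. Only $u$ and $v$ are affected by $e$, and by symmetry it suffices to consider $u$. Let $A:=\E[F_{u,e}]\ge a_u$. Since $e$ is accurate,
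\begin{equation}\label{eq:calibrated}
\rho_e\,P_e\ \le\ c\,x_e .
\end{equation}

Vertex $u$ can stop being free at $e$ in two ways. The first is that it is matched. This has probability $P_e\cdot\Pr[\xi_u\vee\xi_v=1]\le P_e\,\rho_e\le c\,x_e$.

The second is that it is discarded. This requires that $u$ is free, $v$ is not free, and $\xi_u=1$. Lemma~\ref{lem:positive} and the inductive hypothesis for $v$ give $P_e\ge A\,a_v$. Hence
\[
\Pr[F_{u,e}=1,\ F_{v,e}=0]\ =\ A-P_e\ \le\ P_e\Big(\frac1{a_v}-1\Big)\ =\ P_e\,s_v .
\]
Next, we have $\lambda_us_v\le s_u/2$. This is trivial if $s_u=s_v=0$, and otherwise
\[
\lambda_us_v\ =\ s_u\cdot\frac{s_us_v}{s_u^2+s_v^2}\ \le\ \frac{s_u}2
\]
by the AM--GM inequality. Using \eqref{eq:calibrated}, the probability that $u$ is discarded is therefore at most
\[
\lambda_u\,\rho_e\,P_e\,s_v\ \le\ c\,x_e\cdot\frac{s_u}{2}.
\]
In total, $u$ is free after $e$ with probability at least $a_u-c\,x_e(1+s_u/2)$, which is the new value of $a_u$.
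\end{proof}

Taking $\eps=2\cdot10^{-4}$ gives $\kappa-3\eps>0.613$, and so proves the first part of Theorem~\ref{thm:intro-rounding}.

\section{Applications}\label{sec:applications}

\subsection{The philosopher inequality}

The following theorem, with $\eps=2\cdot10^{-4}$, gives Theorem~\ref{thm:intro-main}.

\begin{thm}\label{thm:philosopher}
For every $\eps\in(0,1/10]$, there is an online algorithm for Bayesian bipartite matching with edge arrivals whose expected weight is at least $(\kappa-3\eps)\cdot\opton$. It runs in time polynomial in the input size and $1/\eps$.
\end{thm}
\begin{proof}
Compute an optimal solution $\mathbf x$ of \eqref{LP}. When $e$ arrives with type $j$, declare it active with probability
\[
\frac{x_{e,j}}{p_{e,j}\,(1-y_e)},
\]
which is at most one by the LP constraints. Edges are then active independently, each with probability $\sum_jx_{e,j}/(1-y_e)=r_e$. Conditioned on being active, $e$ has type $j$ with probability $x_{e,j}/x_e$.

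Run the scheme of Theorem~\ref{thm:rounding} on $(x_e)_e$ with these activations. The scheme sees the types only through the activations, and it selects only active edges. So conditioned on $e\in\calM$, the type of $e$ is still $j$ with probability $x_{e,j}/x_e$. Therefore,
\begin{align*}
\E[w(\calM)]&=\sum_e\Pr[e\in\calM]\sum_j\frac{x_{e,j}}{x_e}\,w_{e,j}\\
&\ge(\kappa-3\eps)\sum_{e,j}w_{e,j}\,x_{e,j}&&\text{Theorem~\ref{thm:rounding}}\\
&\ge(\kappa-3\eps)\cdot\opton.&&\text{Proposition~\ref{prop:LP}}\qedhere
\end{align*}
\end{proof}

\subsection{Online edge coloring of multigraphs}

In online edge coloring, each arriving edge must immediately receive a color that differs from the colors of all earlier edges sharing an endpoint with it. Since $1/\kappa<1.6295$, the next theorem gives the second part of Theorem~\ref{thm:intro-rounding}.

\begin{thm}\label{thm:coloring}
For every $\delta>0$ there are a constant $C$ and a polynomial-time online edge-coloring algorithm with the following guarantee. Let an oblivious adversary choose an $n$-vertex bipartite multigraph and an order on its edges. If the algorithm is given an upper bound $\Delta\ge C\log n$ on the maximum degree, then it uses at most $(1/\kappa+\delta)\Delta$ colors with probability at least $1-1/n$.
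\end{thm}

The proof uses the reduction from coloring to rounding of Cohen, Peng and Wajc~\cite{CPW19}, which was applied to multigraphs in~\cite{SW21,NSW25}. Those papers treat vertex arrivals, so Appendix~\ref{app:coloring} gives the argument in full for edge arrivals.

\section{Upper Bounds}\label{sec:limits}

We close with two small examples that limit how far our constants can be improved. The first concerns the relaxation.

\begin{prop}
There is a bipartite instance on which $\opton$ is at most $4/5$ of the value of \eqref{LP}.
\end{prop}
\begin{proof}
Take three edges $e_1=(u,v')$, $e_2=(u',v)$ and $e_3=(u,v)$, arriving in this order. Edge $e_1$ has weight $2$ or $0$, and edge $e_2$ has weight $4$ or $0$, each with equal probability. Edge $e_3$ always has weight $4$. Assigning $1/2$ to the positive type of each edge is feasible for \eqref{LP}, and has value $5$.

An online algorithm that takes $e_1$ cannot take $e_3$, so it earns at most $2+\frac12\cdot4=4$ in expectation. An algorithm that does not take $e_1$ gets at most one of $e_2$ and $e_3$, so it also earns at most $4$.
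\end{proof}

The second example concerns online rounding. Under vertex arrivals, \cite{NSW25} proved an upper bound of $2\sqrt2-2\approx0.828$. Edge arrivals give a slightly stronger bound.

\begin{prop}
No online algorithm rounds all fractional bipartite matchings under edge arrivals with ratio $\gamma>4/5$, even if every edge may be selected.
\end{prop}
\begin{proof}
Reveal two disjoint stars with value $1/2$ on each edge. The first has leaves $u_1,u_2\in L$, and the second has leaves $v_1,v_2\in R$. Let $A$ and $B$ indicate that an edge is selected in the first and in the second star, so that $\E[A],\E[B]\ge\gamma$. The expected number of pairs $(u_i,v_j)$ with both vertices unmatched is
\[
\E[(2-A)(2-B)]\ \le\ \tfrac12\,\E\big[(2-A)^2+(2-B)^2\big]\ =\ 4-\tfrac32\,\E[A+B]\ \le\ 4-3\gamma .
\]
Hence some fixed pair is unmatched with probability at most $1-3\gamma/4$. Reveal a last edge of value $1/2$ on this pair. Then $\gamma/2\le1-3\gamma/4$, and so $\gamma\le4/5$.
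\end{proof}

\appendix
\section*{APPENDIX}

\section{Deferred Proofs of Section~\ref{sec:prelims}: Splitting Edges}\label{app:prelims}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Replace each edge $e$ by $K$ consecutive parallel copies $e_1,\dots,e_K$, each of value $x_e/K\le1/K$. The result is again a fractional matching. Each copy raises the fractional degrees of both endpoints by the same amount, so $y_{e_i}=y_e+(i-1)x_e/K$. The activation probabilities of the copies therefore telescope:
\[
\prod_{i=1}^K(1-r_{e_i})\ =\ \prod_{i=1}^K\frac{1-y_e-i\,x_e/K}{1-y_e-(i-1)x_e/K}\ =\ \frac{1-y_e-x_e}{1-y_e}\ =\ 1-r_e .
\]
If $e$ is inactive, declare all its copies inactive. If $e$ is active, draw the activations of its copies from the product distribution with means $r_{e_i}$, conditioned on at least one copy being active. By the identity above, the copies are then unconditionally independent, with the required means.

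Run the given scheme on the copies, and select $e$ if one of its copies is selected. This can happen only if $e$ is active, and the selected edges form a matching. At most one copy of $e$ is selected, so $e$ is selected with probability at least $K\cdot\gamma\,x_e/K=\gamma\,x_e$.
\end{proof}

\section{Deferred Proofs of Section~\ref{sec:rounding}: The Estimates}\label{app:rounding}

\begin{proof}[Proof of Lemma~\ref{lem:accurate}]
Let $e=(u,v)$ be the $t$-th edge. Condition on any outcome of the earlier simulations for which all earlier edges are accurate. By Lemmas~\ref{lem:positive}, \ref{lem:marginals} and~\ref{lem:budget},
\[
P_e\ \ge\ a_ua_v\ \ge\ \eps .
\]
The estimate $\widehat P_e$ is the mean of $N_t$ independent $\Ber(P_e)$ variables. By the Chernoff bound,
\[
\Pr\big[\,|\widehat P_e-P_e|>\eps P_e/3\,\big]\ \le\ 2\exp\big(-\eps^2N_tP_e/27\big)\ \le\ \frac{\eps}{2t^2}.
\]
Outside this event,
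\[
P_e\ \le\ \frac{\widehat P_e}{1-\eps/3}\ \le\ \frac{1+\eps/3}{1-\eps/3}\,P_e\ \le\ (1+\eps)P_e .
\]
Taking the maximum with $a_ua_v\le P_e$ changes neither bound, so $e$ is accurate. The probability that there is a first inaccurate edge is thus at most $\sum_{t\ge1}\eps/(2t^2)<\eps$.
\end{proof}

\section{Deferred Proofs of Section~\ref{sec:applications}: Edge Coloring}\label{app:coloring}

We use McDiarmid's inequality~\cite{McD89} in the following form. If $Z$ is a function of $k$ independent random variables, and changing any one of them changes $Z$ by at most $1$, then $\Pr[Z>\E[Z]+b]\le\exp(-2b^2/k)$ for all $b>0$.

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Let $\eps\in(0,1/10]$ be a constant, chosen sufficiently small in terms of $\delta$. Set
\[
\gamma:=\kappa-3\eps,\qquad k:=\lceil\eps^2\Delta\rceil,\qquad D_i:=\Delta-i\,(1-2\eps)\gamma k .
\]
For large enough $C$ we have $\Delta\ge\eps^{-2}$, and hence $k\le2\eps^2\Delta$. Let $T$ be the least index with $D_T<\eps\Delta$. Since $D_{T-1}>0$,
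\begin{equation}\label{eq:phases}
(T-1)\,k\ <\ \frac{\Delta}{(1-2\eps)\gamma},
\end{equation}
and in particular $T=O(\eps^{-2})$.

\paragraph{The algorithm.}
Each arriving edge passes through stages $0,1,\dots,T-1$ until it is colored. Let $G_i$ be the multigraph of edges that reach stage $i$. Stage $i$ owns $k$ colors. For each of them it runs an independent copy of the scheme of Theorem~\ref{thm:rounding} on $G_i$, with $x_e=1/D_i$ and with its own activation coins. An edge takes the color of the first copy that selects it, if there is one. An edge that would raise a degree in $G_i$ above $D_i$ skips stage $i$. The edges that remain after the last stage form a multigraph $G_T$, which is colored greedily with new colors. Every color class is a matching, so the coloring is always proper.

\paragraph{One stage.}
The multigraph $G_i$ and its order depend only on the randomness of earlier stages. Condition on this randomness, and suppose that $G_i$ has maximum degree at most $D_i$. Each edge of $G_i$ is colored in stage $i$ with probability at least
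\[
1-\Big(1-\frac\gamma{D_i}\Big)^k\ \ge\ \frac{\gamma k}{D_i}\Big(1-\frac{\gamma k}{2D_i}\Big)\ \ge\ (1-\eps)\,\frac{\gamma k}{D_i},
\]
where the last step uses $k/D_i\le2\eps$. So each vertex has expected degree at most $D_i-(1-\eps)\gamma k$ in $G_{i+1}$. This degree is a function of $k$ independent matchings, and changing one matching changes it by at most $1$. By McDiarmid's inequality with $b=\eps\gamma k$, it exceeds $D_{i+1}$ with probability at most
\[
\exp(-2\eps^2\gamma^2k)\ \le\ \exp(-2\eps^4\gamma^2\Delta).
\]

\paragraph{Counting colors.}
Take a union bound over the $n$ vertices and the $T$ stages. For large enough $C$, with probability at least $1-1/n$, every $G_i$ with $i\le T$ has maximum degree at most $D_i$. In that case the greedy step uses at most $2\eps\Delta$ colors. By \eqref{eq:phases}, the total number of colors is then at most
\[
Tk+2\eps\Delta\ \le\ \Big(\frac{1}{(1-2\eps)(\kappa-3\eps)}+2\eps^2+2\eps\Big)\Delta\ \le\ \Big(\frac1\kappa+\delta\Big)\Delta .\qedhere
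\]
\end{proof}

\end{document}
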